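\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}[1]{{\mathbb{P}^{#1}}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\cali}{\mathcal{I}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The growth of the moduli spaces\\ of instanton bundles on $\C\p3$}
\author{Claude}
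\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The expected dimension of the moduli space of instanton bundles on $\C\p3$ is linear in the charge $c$. We determine the true order of growth in every rank. The moduli space of framed instanton bundles has dimension of order $c^{3/2}$ in ranks $2$ and $3$, and dimension $c^2+O(c)$ in each rank $r\ge4$. The upper bound in ranks $2$ and $3$ comes from a vanishing theorem for the endomorphism bundle. The lower bound comes from theta characteristics on nodal plane curves.

In particular, for large $c$ the moduli space of mathematical instanton bundles has dimension between $c^{3/2}/700$ and $59\,c^{3/2}$, rather than $8c-3$. We also show that the number of its irreducible components tends to infinity with $c$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{An overview}

A \emph{mathematical instanton bundle} of charge $c$ is a stable rank $2$ bundle $E$ on $\p3=\C\p3$ with $c_1(E)=0$, $c_2(E)=c$ and $H^1(E(-2))=0$. Let $\cali(c)$ be the moduli space of these bundles. A well known conjecture \cite[Conjecture 1.2]{CTT} predicts that $\cali(c)$ is smooth and irreducible of dimension $8c-3$. This is true for $c\le5$, by the work of Barth, Hartshorne, Ellingsrud--Str{\o}mme, Le Potier, Katsylo--Ottaviani \cite{KO} and Coand\u{a}--Tikhomirov--Trautmann \cite{CTT}.

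For arbitrary charge, Jardim and Verbitsky \cite{JV} studied the moduli space $\calf_\ell(r,c)$ of instanton bundles of rank $r$ framed along a line $\ell$. Their main theorem on instantons states that $\calf_\ell(r,c)$ is smooth of dimension $4rc$, and hence that $\cali(c)$ is smooth of dimension $8c-3$. It turns out that these formulas fail for large $c$, in every rank. The purpose of this paper is to replace them by estimates whose order of magnitude is optimal. By the dimension of a scheme we mean the largest dimension of its irreducible components.

\begin{theorem}\label{main1}
Every mathematical instanton bundle $E$ of charge $c$ satisfies $h^1(\End E)<59\,c^{3/2}$. For all sufficiently large $c$,
\[
\tfrac1{700}\,c^{3/2}\ \le\ \dim\cali(c)\ <\ 59\,c^{3/2}.
\]
\end{theorem}

All the intermediate orders of magnitude occur as well.

\begin{theorem}\label{main2}
There are constants $n_0$ and $K$ with the following property. For all integers $n\ge n_0$ and $c\ge48n^2$, the space $\cali(c)$ has an irreducible component whose dimension lies between $nc/100$ and $Knc$. In particular, the number of irreducible components of $\cali(c)$ is at least a positive constant times $\log c$.
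\end{theorem}

In higher rank, the exponent changes exactly once, between $r=3$ and $r=4$.

\begin{theorem}\label{main3}
\begin{description}
\item[(i)] If $r=2$ or $3$, and $c$ is sufficiently large, then
\[ \tfrac1{700}\,c^{3/2}\le\dim\calf_\ell(r,c)<236\,c^{3/2}.\]
\item[(ii)] If $r\ge4$ and $c\ge1$, then $c^2+2rc\le\dim\calf_\ell(r,c)\le c^2+4rc$.
\end{description}
In both cases, the upper bound holds for all Zariski tangent spaces and all $c\ge1$.
\end{theorem}

Part (ii) is elementary. The substance of the paper is the exponent $3/2$. We have not optimized the constants, and we do not know whether $c^{-3/2}\dim\cali(c)$ has a limit.

\subsection{The upper bound}

The obstruction space $H^2(\End E)$ is dual to $H^1(\End E(-4))$. In ranks $2$ and $3$ we prove that $H^1(\End E(-j))$ vanishes as soon as $j$ exceeds a fixed multiple of $\sqrt c$ (Theorem \ref{vanishing}). A non-zero class would produce a nilpotent twisted endomorphism of $E$ on a surface of degree $O(\sqrt c)$. We exclude this by the Kawamata--Viehweg vanishing theorem and the intersection theory of the surface. Each twist changes $h^1$ by $O(c)$, and the bound follows.

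\subsection{The lower bound}

Let $Z\subset\p2$ be a general set of $\binom{n+2}2$ points, and consider a curve of degree $2n+3$ with nodes at $Z$. Its theta characteristic $\calo(n)$ has many sections. They all disappear when the gluing is multiplied by $-1$ at each node. We place $m$ such curves in different fibers of $\p2\times\p1\to\p1$, and join them by multiple lines which produce exactly this change of sign. The Serre construction then gives a bundle without cohomology on $\p2\times\p1$, and a birational transformation turns it into an instanton bundle on $\p3$. For $m\ge n$, the charge is of order $mn$, while the number of parameters is of order $mn^2$.

Changing the gluing of a theta characteristic at a node is classical; see Harris \cite{Har} and Catanese \cite{Ca}. Our use of auxiliary disjoint lines follows the construction of 't Hooft bundles \cite{H}. Large families of rank $2$ bundles obtained by varying forms of high degree appear in the work of Ein \cite{E}, though his large families do not consist of instantons.

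\subsection{Relation to earlier work}

Rao \cite{R} used reduction to characteristic $2$ to obtain an upper bound of order $c^2$ for the components of the moduli space of stable rank $2$ bundles which have a suitable reduction. Hauzer and Langer \cite{HL} showed that smoothness and irreducibility fail once instanton sheaves which are not locally free are allowed. Halic and Tajarod \cite{HT} study the open set of instantons with $H^1(\End E(-2))=0$. It is smooth of the expected dimension, so it misses our components of excess dimension.

Our theorems contradict the dimension statements of \cite{JV}. In Remark \ref{gap} we give a counterexample to the proposition on real moment maps on which those statements rest. Theorem \ref{main2} also contradicts the irreducibility of $\cali(c)$ asserted in \cite{T1,T2}; we have not located the step of those papers which fails. No result of \cite{JV,T1,T2,HT} is used below.

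\section{Instanton bundles and their deformations}

\begin{definition}
An {\bf instanton bundle} is a vector bundle $E$ on $\p3$ with $c_1(E)=0$ and
\[ H^0(E(-1))=H^1(E(-2))=H^2(E(-2))=H^3(E(-3))=0. \]
We always assume that $E$ is trivial on some line, and that its {\bf charge} $c=c_2(E)$ is positive. A {\bf framing} along $\ell$ is a trivialization of $E|_\ell$.
\end{definition}

In rank $2$ these are the mathematical instanton bundles; triviality on a general line follows from the Grauert--M\"ulich theorem. The dual of an instanton bundle is again one. An instanton bundle of rank $r$ is the cohomology of a monad $\calo(-1)^c\to\calo^{r+2c}\to\calo(1)^c$; see \cite{BH} and \cite[Theorem 3]{J}. It follows that
\begin{equation}\label{basic}
\begin{gathered}
H^0(E(t))=0\ \ (t\le-1),\qquad H^1(E(t))=0\ \ (t\le-2),\\
H^2(E(t))=0\ \ (t\ge-2),\qquad \chi(E(t))=r\tbinom{t+3}3-c(t+2).
\end{gathered}
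\end{equation}

\begin{claim}\label{plane}
Let $G$ be a bundle on $\p2$ which is trivial on a line. Then $H^0(G(t))=0$ and $h^1(G(t))\le c_2(G)$ for all $t\le-1$.
\end{claim}

\begin{proof}
For $t\le-1$, restriction to the line gives $H^0(G(t-1))=H^0(G(t))$ and $H^1(G(t-1))\subset H^1(G(t))$. Hence $H^0(G(t))=0$. The same holds for $G^*$, so $H^2(G(-1))=0$ and $h^1(G(-1))=-\chi(G(-1))=c_2(G)$.
\end{proof}

\begin{lemma}\label{tangent}
Let $E$ be an instanton bundle of rank $r$ and charge $c$. Suppose that $H^1(\End E(-j))=0$ for some $j\ge4$. Then the Zariski tangent space of $\calf_\ell(r,c)$ at any framing of $E$ has dimension less than $2rcj$. If $r=2$, then also $h^1(\End E)<4cj$.
\end{lemma}

\begin{proof}
Let $P$ be a plane through a line on which $E$ is trivial. Since $c_2(\End E)=2rc$, Claim \ref{plane} gives
\[ h^1(\End E(-i))\le h^1(\End E(-i-1))+2rc\qquad(i\ge1). \]
Therefore $h^2(\End E)=h^1(\End E(-4))\le2rc(j-4)$.

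The tangent space of $\calf_\ell(r,c)$ is $H^1(\End E\otimes I_\ell)$. The sheaf $\End E\otimes I_\ell$ has no $H^0$ (restrict to the planes through $\ell$) and no $H^3$. Its $H^2$ is $H^2(\End E)$, and its Euler characteristic is $-4rc$. Thus the tangent space has dimension $4rc+h^2(\End E)$. In rank $2$, similarly, $h^1(\End E)=8c-3+h^2(\End E)$.
\end{proof}

\section{A vanishing theorem in ranks $2$ and $3$}

\begin{theorem}\label{vanishing}
Let $E$ be an instanton bundle of rank $r$ and charge $c$, and put $k=\lfloor\sqrt{6c}\rfloor$. Then $H^1(\End E(-j))=0$ for $j\ge6k$ if $r=2$, and for $j\ge16k$ if $r=3$.
\end{theorem}

Since $24\sqrt6<59$ and $96\sqrt6<236$, Lemma \ref{tangent} yields the following.

\begin{corollary}\label{upper}
The upper bounds in Theorem \ref{main1} and Theorem \ref{main3} (i) hold for all Zariski tangent spaces and all $c\ge1$. \qed
\end{corollary}

The next two lemmas are valid in any rank.

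\subsection{Reduction to a surface}

\begin{lemma}\label{surface}
Suppose that $H^1(\End E(-j))\ne0$ for some $j\ge k+2$. Then there are an integral surface $S\subset\p3$ of degree $e\le rk$, an integer $n\ge j-rk$, and a non-zero map $\psi:E|_S\to E|_S(-n)$.
\end{lemma}

\begin{proof}
{\bf Step 1:} The sections of $E(k)$ generate it at a general point.

Let $G\subset E$ be a subsheaf of rank $\rho$. Its restrictions to a general plane, and to a general line in that plane, inject into those of $E$. On the line, $G(t)$ has at most $\rho(t+1)$ independent sections for $t\ge0$. Summing over $t$ twice, we obtain $h^0(G(k))\le\rho\binom{k+3}3$. On the other hand, $(k+1)(k+3)>6c$, so \eqref{basic} gives $h^0(E(k))>(r-1)\binom{k+3}3$.

{\bf Step 2:} Choose $s:\calo(-k)^r\to E$ whose determinant $\Phi$, a form of degree $rk$, is non-zero. Let $0\ne\sigma\in\Ext^1(E,E(-j))$. Then $\sigma\circ s$ lies in $H^1(E(k-j))^r=0$. Multiplication by $\Phi$ factors through $s$, by means of the adjugate map. Hence $\Phi\sigma=0$.

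Multiply $\sigma$ by the irreducible factors of $\Phi$, one at a time. We find a form $\Phi_1$ and an irreducible form $\Phi_2$ such that $\Phi_1\Phi_2$ divides $\Phi$, $\Phi_1\sigma\ne0$ and $\Phi_2\Phi_1\sigma=0$. Let $S=\{\Phi_2=0\}$. By the restriction sequence, $\Phi_1\sigma$ comes from a non-zero section of $\End E|_S(-j+\deg\Phi_1\Phi_2)$.
\end{proof}

\subsection{Line subbundles on surfaces}

\begin{lemma}\label{sub}
Let $S\subset\p3$ be an integral surface of degree $e$, let $\phi:\tilde S\to S$ be a resolution, and let $H=\phi^*\calo(1)$. Suppose that a line bundle $L$ on $\tilde S$ admits a non-zero map to $\phi^*E$. Then
\begin{description}
\item[(i)] no positive multiple of $L-eH$ has a non-zero section;
\item[(ii)] $L\cdot H\le c+e^2$.
\end{description}
\end{lemma}

\begin{proof}
(i) Suppose that $M=L-eH$ is $\Q$-linearly equivalent to an effective $\Q$-divisor $\Delta$. After further blow-ups, $\Delta$ has simple normal crossing support. Since $H$ is nef and big, the Kawamata--Viehweg theorem \cite[Section 9.1]{L} shows that
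\[ K_{\tilde S}+M-\lfloor\Delta\rfloor+tH \]
has no higher cohomology for $t\ge1$. Its Euler characteristic is a polynomial of degree $2$ in $t$, so it cannot vanish at all of $t=1,2,3$. Hence $K_{\tilde S}+L+(3-e)H$ has a non-zero section.

The inclusion $\phi_*K_{\tilde S}\subset\omega_S=\calo_S(e-4)$ turns this into a non-zero section of $E|_S(-1)$. That is impossible, because $H^0(E(-1))=H^1(E(-1-e))=0$.

(ii) Let $\Gamma=S\cap P$ be a general plane section. Its preimage $\tilde\Gamma$ is its normalization, and $\phi_*K_{\tilde\Gamma}\subset\calo_\Gamma(e-3)$. By Riemann--Roch and Claim \ref{plane},
\begin{align*}
L\cdot H+(2-e)e-1&\le h^0(\tilde\Gamma,K_{\tilde\Gamma}+L+(2-e)H)\\
&\le h^0(E|_\Gamma(-1))\le h^1(E|_P(-1-e))\le c. \qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem \ref{vanishing}}

Assume that $H^1(\End E(-j))\neq0$, and take $S,e,n,\psi$ from Lemma \ref{surface}. As $n>0$, the coefficients of the characteristic polynomial of $\psi$ are sections of negative line bundles on $S$. Thus $\psi$ is nilpotent. We pull it back to a resolution $\tilde S$.

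\medskip
{\bf Rank 2.} Here $n\ge4k\ge2e$. The kernel of $\psi$ is a line bundle $L\subset\phi^*E$, and $\psi$ induces a non-zero map $L^{-1}\to L(-nH)$. So $2L-nH$ is effective, contrary to Lemma \ref{sub} (i).

\medskip
{\bf Rank 3.} Here $n\ge13k$ and $e\le3k$. If $\psi^2\ne0$, replace $\psi$ by $\psi^2$ and $n$ by $2n$. Then $\psi$ has rank $1$, and its saturated image is contained in its kernel. This gives a filtration of $\phi^*E$ with three torsion-free quotients of rank $1$. Write their first Chern classes as $L$, $L'-L$, $-L'$. Then $L\subset\phi^*E$ and $L'\subset\phi^*E^*$, and $\psi$ shows that
\[ A:=L+L'-nH\quad\text{is effective.} \]
Put $B=L-L'$. A torsion-free sheaf of rank $1$ has $\mathrm{ch}_2\le c_1^2/2$, and $\mathrm{ch}_2(\phi^*E)=-ce$. Therefore
\begin{equation}\label{ch2}
-B^2\le2ce+L^2+L'^2.
\end{equation}

Recall that if $D^2>0$, then $D\cdot H\ne0$, and $D$ or $-D$ is big according to the sign of $D\cdot H$. By Lemma \ref{sub} (i), neither $L-eH$ nor $L'-eH$ is big. The class $eH-L$ is not big either, since
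\[ L'-eH=(eH-L)+A+(n-2e)H. \]
Hence $(L-eH)^2\le0$. Lemma \ref{sub} (ii) now gives $L^2\le2e\,L\cdot H\le2e(c+e^2)$. The same holds for $L'$, so \eqref{ch2} becomes
\[ -B^2\le6ce+4e^3. \]

Adding $A$ to the two classes $(n-2e)H\pm B$ gives $2(L-eH)$ and $2(L'-eH)$. So neither of these two classes is big. Choose the sign with $\pm B\cdot H\ge0$. The corresponding class has positive degree, hence non-positive square, and it follows that $(n-2e)^2e\le-B^2$. We arrive at
\[ 49k^2\le(n-2e)^2\le6c+4e^2<(k+1)^2+36k^2, \]
which is absurd. \qed

\section{A subcanonical curve in $\p2\times\p1$}

Let $X=\p2\times\p1$, with coordinate $t$ on the second factor. Denote by $h$ and $\tau$ the classes of $\calo(1,0)$ and $\calo(0,1)$. A {\bf horizontal line} is a curve $\{z\}\times\p1$. Fix $m\ge1$ and a sufficiently large integer $n$, and set
\[ d=2n+3,\qquad\delta=\lfloor7n/4\rfloor,\qquad\nu=n+\delta,\qquad N=2\nu+3=d+2\delta. \]
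The required lower bound on $n$ does not depend on $m$.

\subsection{Nodal plane curves}

Let $Z\subset\p2$ be a general set of $\binom{n+2}2$ points. Then
\begin{equation}\label{interp}
H^0(\calo_{\p2}(n))\longrightarrow H^0(\calo_Z(n))\quad\text{is an isomorphism.}
\end{equation}
By \cite{AH}, general double points in $\p2$ impose independent conditions on the forms of a given degree $\ge5$, provided that the number of conditions is at most the dimension of the space of forms. For large $n$ we have $3|Z|\le\binom{\delta+1}2$, because $3/2<49/32$. Thus $H^1(I_Z^2(\delta-1))=0$, and $I_Z^2$ is $\delta$-regular. In particular, $I_Z^2(\delta)$ and $I_Z^2(d)$ are globally generated.

Choose general $R\in H^0(I_Z^2(\delta))$ and $F\in H^0(I_Z^2(d))$. Bertini's theorem on the blow-up of $Z$ gives the following properties.
\begin{itemize}
\item The curve $F=0$ has nodes at $Z$ and is smooth elsewhere.
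\item At each $z\in Z$, the quadratic parts of $F$ and $R$ are coprime.
\item Away from $Z$, the curves $F=0$ and $R=0$ meet transversally, in a set $B$ of $d\delta-4|Z|$ points.
\end{itemize}

A pencil of binary quadrics without base points is spanned by two squares. Also $\gm_z^3\subset(x^2,y^2)$ for any affine coordinates $x,y$ centered at $z$. So at each $z\in Z$ we can fix such coordinates with
\begin{equation}\label{M}
\begin{pmatrix}F\\R\end{pmatrix}=M\begin{pmatrix}x^2\\y^2\end{pmatrix},\qquad M\in GL_2(\calo_{\p2,z}).
\end{equation}
Let $W_z\subset\p2$ be the finite scheme with ideal $(xy)+\gm_z^3$.

Choose coprime forms $a,b\in H^0(\calo(0,m))$, where $a$ has simple zeros $t_1,\dots,t_m\ne0,\infty$. For a general $f\in H^0(\calo(d-\delta,m))$, put
\[ g=bF+fR,\qquad f_i=\frac{f(\cdot,t_i)}{b(t_i)},\qquad C_i=\{F+f_iR=0\}\subset\p2. \]
Then $(f_1,\dots,f_m)$ is a general $m$-tuple of forms of degree $d-\delta$. Each $C_i$ has nodes at $Z$ and is smooth elsewhere, since this is an open condition which holds for $f_i=0$. The forms $b$ and $f$ have no common zero on $B\times\p1$. We write
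\[ C=\{a=g=0\}=\bigsqcup_iC_i\times\{t_i\}. \]

\subsection{Attaching multiple lines}

\begin{proposition}\label{curve}
There is a local complete intersection curve $Y_0\subset X$, with support $C\cup((B\cup Z)\times\p1)$, such that
\begin{description}
\item[(i)] $Y_0$ coincides with $C$ away from $(B\cup Z)\times\p1$;
\item[(ii)] $Y_0$ has multiplicity $2$ along $B\times\p1$ and $10$ along $Z\times\p1$;
\item[(iii)] $Y_0$ contains $W_z\times\p1$ for every $z\in Z$;
\item[(iv)] the determinant of the normal bundle of $Y_0$ is $\calo_{Y_0}(N,0)$.
\end{description}
\end{proposition}

\begin{proof}
{\bf Step 1:} We define $Y_0$ away from $Z\times\p1$.

Consider the part of the surface $g=0$ which lies outside $Z\times\p1$ and outside $\{b=f=0\}$. There,
\[ w=R/b=-F/f \]
is a regular section of $\calo(\delta,-m)$. Its zero scheme is $B\times\p1$, and the surface is smooth along these lines. Let $Y_0$ be the divisor $aw^2=0$. It is closed in $X\setminus(Z\times\p1)$. The equations $g$ and $aw^2$ have bidegrees $(d,m)$ and $(2\delta,-m)$. Hence $g\wedge aw^2$ trivializes $\det(I_{Y_0}/I_{Y_0}^2)(N,0)$.

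{\bf Step 2:} We define $Y_0$ near $\{z\}\times\p1$, for $z\in Z$.

Let $U$ be a small affine neighborhood of $z$, containing no other point of $B\cup Z$. By \eqref{M},
\[ g=\alpha x^2+\beta y^2,\qquad(\alpha,\beta)=(b,f)M. \]
Since each $C_i$ has a node at $z$, we may assume that $\alpha\beta$ does not vanish on $U\times\{t_i\}$. On $U\times\p1$ consider the bundle
\[ V=\calo\oplus\calo\oplus\calo(0,-m)\oplus\calo\oplus\calo\oplus\calo(0,m), \]
with fiber coordinates $(p_1,p_2,p_3,q_1,q_2,q_3)$ and symplectic form $\omega=\sum dp_i\wedge dq_i$. Put $\gamma=\alpha y^3+\beta x^3-axy$. Define $v_1,v_2:\calo(0,-m)\to V$ and $v_3:\calo\to V$ by
\begin{equation}\label{matrix}
\begin{pmatrix}v_1\\v_2\\v_3\end{pmatrix}=
\begin{pmatrix}
a&\beta x&y&\alpha&0&-\beta^2\\
\alpha y&a&-x&0&\beta&\alpha^2\\
y^4&-x^4&0&xy^2&-x^2y&\gamma
\end{pmatrix}.
\end{equation}
These are pairwise orthogonal:
\begin{align*}
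\omega(v_1,v_2)&=\beta^2x+\alpha^2y-\alpha^2y-\beta^2x=0,\\
\omega(v_1,v_3)&=axy^2-\beta x^3y+y\gamma-\alpha y^4=0,\\
\omega(v_2,v_3)&=\alpha xy^3-ax^2y-x\gamma+\beta x^4=0.
\end{align*}
On $\{z\}\times\p1$, neither $(a,\alpha)$ nor $(a,\beta)$ vanishes, so $v_1,v_2$ are independent. After shrinking $U$, they are independent on $U\times\p1$. Then $\langle v_1,v_2\rangle^\perp/\langle v_1,v_2\rangle$ is a rank $2$ bundle whose determinant is trivialized by $\omega$. Let $s$ be its section induced by $v_3$, and let $Y_z$ be the zero scheme of $s$. Its ideal is generated by the $3\times3$ minors of \eqref{matrix}. All entries of $v_3$ lie in the ideal of $W_z$, so $Y_z\supset W_z\times\p1$.

Take a point of $Y_z$ with $(x,y)\ne(0,0)$. The third column shows that $v_3=\mu(xv_1+yv_2)$ there, for a scalar $\mu$. Thus
\[ y^4=\mu(ax+\alpha y^2),\quad-x^4=\mu(ay+\beta x^2),\quad xy^2=\mu\alpha x,\quad-x^2y=\mu\beta y, \]
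and $\mu\ne0$. If $x\ne0$, we get in turn $y^2=\mu\alpha$, then $a=0$, then $x^2=-\mu\beta$, and so $g=0$. The case $y\ne0$ is similar. Hence $Y_z$ is supported in $C\cup(\{z\}\times\p1)$. It is therefore a local complete intersection curve, and $\omega$ trivializes the determinant of its conormal bundle.

{\bf Step 3:} We compare the two constructions.

Where $\alpha\beta\ne0$, the equations $q_1=q_2=0$ define a complement to $\langle v_1,v_2\rangle$ in $\langle v_1,v_2\rangle^\perp$, with symplectic coordinates $p_3,q_3$. The section $s$ is represented in this complement by $v_3-(xy^2/\alpha)v_1+(x^2y/\beta)v_2$. Its coordinates are
\[ s_1=-\frac{xy\,g}{\alpha\beta},\qquad s_2=-axy+g\lambda,\qquad\text{where }\lambda=\frac{\beta x}\alpha+\frac{\alpha y}\beta. \]
At the points of $C$ over $U\setminus\{z\}$ we have $xy\ne0$, so $(s_1,s_2)=(g,a)$. Thus $Y_z$ glues to the curve of Step 1.

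At these points $(x^2,y^2)=w_0(-\beta,\alpha)$, with $w_0=y^2/\alpha$. Equation \eqref{M} gives $w=(\det M)w_0$. Hence, in the determinant of the conormal bundle,
\[ s_1\wedge s_2=\frac{x^2y^2}{\alpha\beta}\,g\wedge a=-w_0^2\,g\wedge a=-(\det M)^{-2}\,g\wedge aw^2. \]
Since $\det M$ is a unit on $U$, the trivialization of Step 1 extends to a trivialization over all of $Y_z$. This proves (iv).

Finally, fix a general $t$. The curve $s_2=0$ has a node at $z$, with tangent cone $xy$. Modulo $s_2$, the function $s_1$ is a unit times $g^2\lambda$. The tangent cone of $g^2\lambda$ has degree $5$ and is coprime to $xy$. So the multiplicity along $\{z\}\times\p1$ is $10$.
\end{proof}

\subsection{An ineffective theta characteristic}

Fix an integer $u$ with $0\le u<d$. Let $T\subset\p2$ be a general set of $\binom N2+1+u$ points, and put
\[ Y=Y_0\sqcup(T\times\p1). \]
The determinant of the normal bundle of $Y$ is $\calo_Y(N,0)$, so $\omega_Y=\calo_Y(2\nu,-2)$. We also have
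\begin{equation}\label{degrees}
Y\cdot h=md,\qquad Y\cdot\tau=2|B|+10|Z|+|T|=2d\delta+2|Z|+|T|.
\end{equation}

\begin{proposition}\label{theta}
$H^0(\calo_Y(\nu,-1))=0$.
\end{proposition}

\begin{proof}
Let $\varphi$ be a section. If $W\subset\p2$ is a finite scheme, then $\calo(\nu,-1)$ has no cohomology on $W\times\p1$. So $\varphi$ vanishes on $B\times\p1$ and on every $W_z\times\p1$.

{\bf Step 1:} The restriction $\varphi_i$ of $\varphi$ to $C_i\times\{t_i\}$ is zero.

On $C_i$, the form $R$ has simple zeros at $B$, vanishes to order exactly $2$ on each branch at $Z$, and has no other zeros. The section $\varphi_i$ vanishes at $B$, and lies in $(xy)+\gm_z^3$ at each $z\in Z$. Therefore $\varphi_i/R$ is a regular section of $\calo(n)$ on the normalization $\tilde C_i$.

The two branches at $z$ have the form $y=\pm\kappa x+O(x^2)$. The functions $x^2$ and $y^2$, and hence $R$, have the same leading term on both branches. The function $xy$ has opposite leading terms. It follows that $\varphi_i/R$ takes \emph{opposite} values at the two points over $z$.

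Now consider the exact sequence
\[ 0\to H^0(\calo_{C_i}(n))\to H^0(\calo_{\tilde C_i}(n))\to\C^Z\to H^1(\calo_{C_i}(n)). \]
As $\omega_{C_i}=\calo(2n)$, the last map is dual to the evaluation map \eqref{interp}, up to a non-zero factor at each node. It is thus injective, and $\varphi_i/R$ is the restriction of a form of degree $n$. Such a form takes \emph{equal} values at the two points over $z$. So it vanishes on $Z$, and is zero by \eqref{interp}.

{\bf Step 2:} By Step 1, $\varphi$ is supported on horizontal lines. It is then annihilated by the ideal of $Y'=Y\cap(W\times\p1)$, for some finite scheme $W$. By duality on $Y$,
\[ \varphi\in\Hom(\calo_{Y'}(\nu,-1),\omega_Y)=H^1(\calo_{Y'}(\nu,-1))^*. \]
This space is zero, because $H^1(\calo_{W\times\p1}(\nu,-1))=0$ surjects onto $H^1(\calo_{Y'}(\nu,-1))$.
\end{proof}

\section{From $\p2\times\p1$ to $\p3$}

A sheaf is called {\bf acyclic} if all its cohomology groups vanish. In this section we construct an acyclic rank $2$ bundle on $X$ with determinant $K_X$, and transfer it to $\p3$.

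\subsection{A birational map}\label{birat}

Choose a general line $\Lambda\subset\p2$ and general points $z_0,z_\infty\in\Lambda$. Let $\tilde X\to X$ be the blow-up of the points $o_0=(z_0,0)$ and $o_\infty=(z_\infty,\infty)$, with exceptional planes $P_0$ and $P_\infty$.

\begin{definition}
A {\bf test curve of the first kind} is a line in $\p2\times\{0\}$ through $o_0$, or a line in $\p2\times\{\infty\}$ through $o_\infty$. A {\bf test curve of the second kind} is a smooth curve of bidegree $(1,1)$ in $\Lambda\times\p1$ through both points.
\end{definition}

In suitable coordinates on $\p2$, the birational map
\[ \p3\dashrightarrow X,\qquad[x_0:x_1:x_2:x_3]\mapsto\big([x_0x_1:x_1x_2:x_0x_3],\ x_1/x_0\big) \]
is resolved by blow-ups $\tilde X\to X'\to\p3$. Here $X'$ is the blow-up of the line $x_0=x_1=0$, with exceptional divisor $D$. The map $\tilde X\to X'$ blows up the two disjoint strict transforms of the lines $x_1=x_3=0$ and $x_0=x_2=0$, with exceptional divisors $D_0$ and $D_\infty$.

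To check this, let $e_0,\dots,e_3$ be the rays of the fan of $\p3$. The blow-ups add $e_0+e_1$, and then $e_1+e_3$ and $e_0+e_2$. The three rays $e_2,e_3,e_0+e_1$ and the two opposite rays $e_1+e_3,e_0+e_2$ are those of the fan of $X$. Subdividing two of its maximal cones by
\[ e_1=(e_1+e_3)+e_2+(e_0+e_1),\qquad e_0=(e_0+e_2)+e_3+(e_0+e_1) \]
gives the same fan as before. One reads off the following facts.
\begin{itemize}
\item $D_0$ and $D_\infty$ are the strict transforms of $\p2\times\{0\}$ and $\p2\times\{\infty\}$. Their fibers over $X'$ are the strict transforms of the test curves of the first kind.
\item The pullback of $D$ is the strict transform of $\Lambda\times\p1$. The fibers of $D$ over $\p3$ are the isomorphic images of the strict transforms of the test curves of the second kind, and of the lines $\{z_0\}\times\p1$ and $\{z_\infty\}\times\p1$.
\item The hyperplane class of $\p3$ pulls back to $H=h+\tau-P_0-P_\infty$.
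\end{itemize}

\subsection{The Serre construction}

\begin{proposition}\label{serre}
There is a rank $2$ bundle $\cale$ on $X$, with an exact sequence
\begin{equation}\label{seq}
0\to\calo\xrightarrow{\ s\ }\cale\to I_Y(N,0)\to0,
\end{equation}
whose restriction to every test curve is $\calo(\nu+1)\oplus\calo(\nu+2)$.
\end{proposition}

\begin{proof}
{\bf Step 1:} Existence of locally free extensions.

As in \cite[Section 1]{H}, the isomorphism between the determinant of the normal bundle and $\calo_Y(N,0)$ gives an exact sequence
\[ 0\to\Ext^1(I_Y(N,0),\calo)\to H^0(\calo_{Y_0})\oplus\C^T\to H^2(\p2,\calo(-N)). \]
An extension is locally free if its image in the middle term vanishes nowhere. On $\C^T$, the last map is dual to the evaluation of forms of degree $N-3$. By the choice of $|T|$,
\begin{equation}\label{Tlarge}
H^0(I_{T\setminus\{z\}}(N-2))=0\quad\text{for every }z\in T.
\end{equation}
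So each $\C^{T\setminus\{z\}}$ surjects onto $H^2(\calo(-N))$. It follows that the extension classes whose component on $Y_0$ is $1$ form a non-empty affine space $\mathcal A$. Its general element $\xi$ defines a vector bundle $\cale_\xi$.

{\bf Step 2:} A test curve $\Gamma$ meets $Y$ in a divisor $\Theta$ of degree $\mu\le10$.

A test curve of the first kind misses $C$. It meets at most one horizontal component of $Y$, because $z_0,z_\infty$ are general. Since $Y$ is flat over $\p1$ near $0$ and $\infty$, the bound follows from Proposition \ref{curve} (ii).

The surface $\Lambda\times\p1$ misses the horizontal components and meets $C$ in finitely many points. For general $z_0,z_\infty$, a test curve of the second kind contains at most one of them. It is transversal to $a=0$, so $\mu\le1$.

{\bf Step 3:} For fixed $\Gamma$, the classes $\xi$ for which $\cale_\xi|_\Gamma$ has the wrong splitting type have codimension at least $2$ in $\mathcal A$.

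The restriction $\cale_\xi|_\Gamma$ is an extension of $\calo(N-\mu)$ by $\calo(\mu)$, with a class in $H^1(\Gamma,\calo(2\mu-N))$. The curve $\Gamma$ projects isomorphically onto a line $\bar\Gamma\subset\p2$. Put $T'=T\setminus\bar\Gamma$; this omits at most one point of $T$.

Adding to $\xi$ the pullback of $v\in\Ext^1_{\p2}(I_{T'}(N),\calo)$ keeps it in $\mathcal A$. Away from $T'\times\p1$, the class $v$ is given by a cocycle $v_{ij}$ with values in $\calo(-N,0)$. There, $\cale_{\xi+v}$ is obtained from $\cale_\xi$ by regluing with the maps $\zeta\mapsto\zeta+v_{ij}(s\wedge\zeta)s$. So the extension class on $\Gamma$ changes by the image of $v$ under
\[ \Ext^1_{\p2}(I_{T'}(N),\calo)\to H^1(\bar\Gamma,\calo(-N))\to H^1(\Gamma,\calo(2\mu-N)), \]
where the second map is multiplication by the square of the equation of $\Theta$. The second map is surjective. The cokernel of the first one injects into
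\[ \Ext^2(I_{T'}(N),\calo(-1))=H^0(I_{T'}(N-2))^*, \]
which is zero by \eqref{Tlarge}.

It thus suffices to compute the codimension in $H^1(\Gamma,\calo(2\mu-N))$. Write $N-2\mu=2\rho+1$, so that this space has dimension $2\rho$. An extension has summands whose degrees differ by more than $1$ exactly when its class is annihilated by a non-zero form of degree $\rho-1$. Each such form annihilates a subspace of dimension $\rho-1$. Hence these classes form a set of dimension at most $2\rho-2$.

The test curves move in three one-parameter families. By Step 3, a general $\xi$ has the required splitting on all of them.
\end{proof}

\subsection{Blowing down}

For a rank $2$ bundle we write $\Delta=4c_2-c_1^2$.

\begin{lemma}\label{blowdown}
Let $\pi:\tilde V\to V$ be the blow-up of a smooth projective threefold along a smooth connected curve, with exceptional divisor $D$. Let $\tilde G$ be a rank $2$ bundle with determinant $K_{\tilde V}$ which restricts to $\calo\oplus\calo(-1)$ on every fiber of $D$. Put $G=\pi_*\tilde G$. Then
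\begin{description}
\item[(i)] $G$ is a rank $2$ bundle with determinant $K_V$ and the same cohomology as $\tilde G$, and $\tilde G/\pi^*G$ is a line bundle on $D$;
\item[(ii)] $c_2(\tilde G)\cdot\pi^*A=c_2(G)\cdot A$ for every divisor $A$ on $V$;
\item[(iii)] $h^2(\End G)\le h^2(\End\tilde G)$;
\item[(iv)] if $\Delta(\tilde G)\cdot D+D^3>0$, then $\tilde G$ can be recovered canonically from $G$.
\end{description}
\end{lemma}

\begin{proof}
On $D$ there is an exact sequence $0\to L_1\to\tilde G|_D\to L_2\to0$, where $L_1$ and $L_2$ are line bundles of degrees $0$ and $-1$ on the fibers. Let $G_1$ be the kernel of $\tilde G\to L_2$. It is locally free, and
\begin{equation}\label{onD}
0\to L_2(-D)\to G_1|_D\to L_1\to0
\end{equation}
shows that it is trivial on the fibers. The conormal bundle of a fiber is $\calo\oplus\calo(1)$, so $G_1$ is trivial on the formal neighborhood of each fiber. By the theorem on formal functions, $G_1$ is the pullback of a vector bundle. Since $R\pi_*L_2=0$, this bundle is $G=R\pi_*\tilde G$. This proves (i).

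Next,
\[ c_2(\tilde G)=\pi^*c_2(G)+\pi^*c_1(G)\cdot D+D^2-c_1(L_2), \]
where the last class is pushed forward from $D$. Both $\calo_D(D)$ and $L_2$ have degree $-1$ on the fibers, and (ii) follows.

For (iii), use the exact sequence
\[ 0\to\End\tilde G\to\pi^*G^*\otimes\tilde G\to\tilde G|_D\otimes L_2^{-1}(D)\to0. \]
The middle term has the cohomology of $\End G$. The last term is $\calo\oplus\calo(-1)$ on the fibers, so it has no $H^2$.

Finally, \eqref{onD} is pulled back from the center of the blow-up. Let $\epsilon$ be the degree of the subbundle minus that of the quotient, computed on this curve. Then
\[ -\Delta(\tilde G)\cdot D=(L_1-L_2)^2=D^3-2\epsilon. \]
Under the hypothesis of (iv) we have $\epsilon>0$. So \eqref{onD} comes from the Harder--Narasimhan filtration of $G$ on the curve, and $\tilde G(-D)$ is the kernel of $\pi^*G\to L_1$.
\end{proof}

\subsection{The instanton bundle}

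\begin{proposition}\label{instanton}
The bundle $\cale$ of Proposition \ref{serre} gives rise to a mathematical instanton bundle $E$ with the following properties.
\begin{description}
\item[(i)] Its charge is $c=md+u+c_0(n)$, where $c_0(n)=\frac{249}{16}n^2+O(n)$ depends only on $n$.
\item[(ii)] $h^2(\End E)\le h^2(\End\cale)$.
\item[(iii)] The isomorphism class of $E$ determines that of $\cale$.
\end{description}
\end{proposition}

\begin{proof}
{\bf Step 1:} Construction of $E$.

Put $\calg=\cale(-\nu-3,-1)$, so that $\det\calg=K_X$. All the line bundles $\calo(j,-1)$ are acyclic. Thus \eqref{seq} gives $H^i(\calg)=H^{i-1}(\calo_Y(\nu,-1))$. By Proposition \ref{theta} and Serre duality, $\calg$ is acyclic.

Let $\tilde\calg$ be the pullback of $\calg$ to $\tilde X$, twisted by $\calo(P_0+P_\infty)$. The derived direct image of this line bundle is $\calo_X$. Hence $\tilde\calg$ is acyclic, and its determinant is $K_{\tilde X}$. By Proposition \ref{serre}, it restricts to $\calo\oplus\calo(-1)$ on the strict transform of every test curve. Applying Lemma \ref{blowdown} to $D_0$ and $D_\infty$, we get a bundle $\calg'$ on $X'$.

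The strict transforms of the test curves of the second kind miss $D_0\cup D_\infty$, so $\calg'$ is $\calo\oplus\calo(-1)$ on their images. Two fibers of $D$ remain. The line $\{z_0\}\times\p1$ misses $Y$, so $\cale$ is trivial on it, and $\tilde\calg$ is trivial on its strict transform. This strict transform meets $D_0\cup D_\infty$ once, transversally. By Lemma \ref{blowdown} (i), the restriction of $\calg'$ has colength $1$ in $\calo^2$, so it is $\calo\oplus\calo(-1)$. The same applies to $z_\infty$.

We may therefore apply Lemma \ref{blowdown} to $D$. The result is an acyclic bundle on $\p3$ with determinant $\calo(-4)$. We denote it by $E(-2)$. Property (ii) follows from Lemma \ref{blowdown} (iii), since $\End\tilde\calg$ is the pullback of $\End\cale$.

{\bf Step 2:} The charge.

We have $c_2(\calg)=[Y]-\nu(\nu+3)h^2+3h\tau$ and $P_0^3=P_\infty^3=1$. By Lemma \ref{blowdown} (ii),
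\[ c+4=c_2(\tilde\calg)\cdot H=c_2(\calg)\cdot(h+\tau)-2. \]
With \eqref{degrees}, this gives (i), where
\[ c_0(n)=2d\delta+2|Z|+\tbinom N2-\nu(\nu+3)-2=\big(7+1+\tfrac{121}{16}\big)n^2+O(n). \]

{\bf Step 3:} Stability.

Suppose that $H^0(E)\ne0$, and let $j\le0$ be minimal with $H^0(E(j))\ne0$. As $c+j^2>0$, a section of $E(j)$ vanishes on a non-empty curve $\Gamma$. The sequence
\[ 0\to\calo(-j-2)\to E(-2)\to I_\Gamma(j-2)\to0 \]
gives $H^1(\calo_\Gamma(j-2))=H^3(\calo(-j-2))=0$. But $H^1(\calo_\Gamma(j-2))$ surjects onto the $H^1$ of a line bundle of degree at most $-2$ on an integral curve, which is non-zero. Hence $E$ is stable.

{\bf Step 4:} Recovering $\cale$.

We check the hypothesis of Lemma \ref{blowdown} (iv). The class $\Delta(\tilde\calg)$ is the pullback of $4[Y]-N^2h^2$. For $D_0$ and $D_\infty$, whose cubes are $-1$, the relevant number is $4Y\cdot\tau-N^2-1$. It is positive because $|T|>\binom N2$.

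The divisor $D$ has $D^3=-2$. It meets the centers of $\tilde X\to X'$ in two points, and pulls back to $h-P_0-P_\infty$. Lemma \ref{blowdown} (i) and (ii) give $\Delta(\calg')\cdot D=4md-2$. The relevant number is thus $4md-4>0$, and (iii) follows.
\end{proof}

The next estimate is needed only for Theorem \ref{main2}. The implied constants are absolute.

\begin{lemma}\label{local}
$h^2(\End\cale)=O(n^2m)$.
\end{lemma}

\begin{proof}
The curve $Y$ has no embedded points. Intersecting it with general divisors of classes $h$ and $\tau$, we obtain from Proposition \ref{theta}
\[ h^0(\calo_Y(j,l))\le(j-\nu)\,Y\cdot h+(l+1)\,Y\cdot\tau\qquad(j\ge\nu,\ l\ge-1). \]
The left side is non-decreasing in all integers $j$ and $l$. By \eqref{degrees},
\begin{equation}\label{small}
h^0(\calo_Y(j,l))=O(n^2m)\qquad\text{for }j\le d+10\delta,\ l\le4m.
\end{equation}

We have $h^2(\End\cale)=h^1(\End\cale(-3,-2))$. Tensoring \eqref{seq} with $\cale^*(-3,-2)$, we bound this by
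\[ h^1(\cale(-N-3,-2))+h^1(\cale(-3,-2))+h^0(\cale|_Y(-3,-2)). \]
The first two terms are $O(n^2m)$, by \eqref{seq}, \eqref{small} and the K\"unneth formula. For the third, it suffices to embed the normal bundle $\cale|_Y$ into $\calo_Y(d+10\delta,4m)^2$. Such an embedding exists if $(I_Y/I_Y^2)(d+10\delta,4m)$ is generated by global sections at every generic point of $Y$: take two general sections and dualize.

The forms $R^{10}g$ and $R^{10}a$ vanish on $Y_0$, as one checks at the generic points. They generate its ideal at the generic points of $C$. Near a horizontal component of $Y$, there are equations of $Y$ of degree at most $3m$ in $t$ which generate $I_Y$ at the generic point. Over $Z$ we take the minors of \eqref{matrix}, over $B$ the forms $g$ and $aR^2$, and over $T$ two local coordinates on $\p2$. After multiplication by $a$, their classes in $I_Y/I_Y^2$ are supported on that component. As $\calo(1,0)$ is trivial near it, they extend by zero to global sections of any degree in $\p2$. This gives the required sections.
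\end{proof}

\section{Moduli spaces of instanton bundles}

\subsection{Mathematical instanton bundles}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $n$ be large enough for the preceding constructions, and such that $0<c_0(n)\le16n^2-d$. Given $c\ge48n^2$, write $c-c_0(n)=md+u$ with $0\le u<d$. Then
\[ 2c/3\le md\le c. \]

Fix $Z,F,R,a,b,T,\Lambda,z_0,z_\infty$, and let $f$ vary. The construction of $E$ is algebraic in $f$. Indeed, we can perform it over the function field of $H^0(\calo(d-\delta,m))$, choose a general rational point of the affine space $\mathcal A$, and spread out. We obtain a rational map
\[ H^0(\calo(d-\delta,m))\dashrightarrow\cali(c). \]

By Proposition \ref{instanton} (iii), the bundle $E$ determines $\cale$. Take $z\notin B\cup Z\cup T$. The restriction of $\cale$ to $\{z\}\times\p1$ has degree zero, so it is non-trivial exactly when $s$ has a zero on this line. This happens exactly when $z\in\bigcup C_i$. Thus $E$ determines the plane curve $\bigcup C_i$, and hence $(f_1,\dots,f_m)$ up to finitely many choices. The image of the rational map therefore has dimension at least
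\[ m\binom{d-\delta+2}2\ \ge\ \frac{2c}{3(2n+3)}\cdot\frac{n^2}{32}\ \ge\ \frac{nc}{100}\qquad(n\ge36). \]

Take an irreducible component of $\cali(c)$ containing this image. By Proposition \ref{instanton} (ii) and Lemma \ref{local}, its dimension is at most
\[ h^1(\End E)=8c-3+h^2(\End E)=O(c+n^2m)=O(nc). \]
This proves the first assertion. For the second, let $n$ run through a geometric progression of ratio greater than $100K$ between $n_0$ and $\sqrt{c/48}$. The resulting components have distinct dimensions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The upper bound is Corollary \ref{upper}. For the lower bound, apply Theorem \ref{main2} with $n=\lfloor\sqrt{c/48}\rfloor$, and note that $100\sqrt{48}<700$.
\end{proof}

\subsection{Framed instanton bundles}

We recall the ADHM description. Let $V$ and $W$ be vector spaces of dimensions $c$ and $r$. A quadruple $A,B\in\End V$, $I\in\Hom(W,V)$, $J\in\Hom(V,W)$ is {\bf regular} if no proper subspace invariant under $A$ and $B$ contains the image of $I$, and no non-zero invariant subspace lies in the kernel of $J$. Consider the quadruples which depend linearly on homogeneous coordinates $[z:w]\in\p1$, are regular at every point of $\p1$, and satisfy
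\begin{equation}\label{adhm}
[A,B]+IJ=0.
\end{equation}
The space $\calf_\ell(r,c)$ is the quotient of the scheme of such quadruples by the free action of $GL(V)$; see \cite[Main Theorem]{FJ}, and \cite{HL,HJM} for the scheme structure.

\begin{proof}[Proof of Theorem \ref{main3}]
(i) The upper bound is Corollary \ref{upper}. Each irreducible component of $\cali(c)$ is invariant under $PGL_4$, so its general member is trivial on $\ell$. Hence $\dim\calf_\ell(2,c)\ge\dim\cali(c)$. Adding a trivial summand gives an injective map $\calf_\ell(2,c)\to\calf_\ell(3,c)$. The lower bound now follows from Theorem \ref{main1}.

(ii) Write $W=W_1\oplus W_2$, with $\dim W_i\ge2$. Take $B=0$, let $I$ vanish on $W_2$, and let $J$ take values in $W_2$. Then \eqref{adhm} holds for every $A$.

Consider the constant pairs $(A,I)$ for which an invariant subspace of dimension $j<c$ contains the image of $I$. They form a cone of codimension at least $(c-j)\dim W_1\ge2$. The same holds for the dual condition on $(A,J)$. So a general linear family $(A,0,I,J)$ is regular at every point of $\p1$. These families depend on $2c^2+2rc$ parameters, and subtracting $\dim GL(V)$ gives the lower bound.

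At a regular quadruple, the differential of $[A,B]+IJ$ is surjective. Indeed, an endomorphism orthogonal to its image commutes with $A$ and $B$ and kills the image of $I$, so it is zero. Hence the coefficients of $z^2$ and $w^2$ in \eqref{adhm} give $2c^2$ equations with independent differentials. Every tangent space of $\calf_\ell(r,c)$ thus has dimension at most
\[ (4c^2+4rc)-2c^2-c^2=c^2+4rc. \qedhere \]
\end{proof}

\begin{remark}\label{gap}
The argument of \cite{JV} relies on the proposition in Section 6 of that paper. It states that, for a flat hyperk\"ahler manifold, the real moment map is constant along every twistor section on which the holomorphic moment maps vanish. This fails already for the ADHM data with $c=1$ and $r=2$. Take
\[ A=B=0,\qquad I=(2z,\ w),\qquad J=2\,(w,\ -2z)^{t}. \]
This section is regular everywhere and satisfies \eqref{adhm}. With the normalization $|z|^2+|w|^2=1$, the real moment map along it is
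\[ II^\dagger-J^\dagger J=-3\,(4|z|^2+|w|^2), \]
which is not constant.
\end{remark}

\begin{thebibliography}{HJM}

\bibitem[AH]{AH} J. Alexander, A. Hirschowitz, \emph{Polynomial interpolation in several variables}, J. Algebraic Geom. 4 (1995), 201--222.

\bibitem[BH]{BH} W. Barth, K. Hulek, \emph{Monads and moduli of vector bundles}, Manuscripta Math. 25 (1978), 323--347.

\bibitem[Ca]{Ca} F. Catanese, \emph{Generic invertible sheaves of 2-torsion and generic invertible thetacharacteristics on nodal plane curves}, in: Algebraic Geometry, Sitges 1983, Lecture Notes in Math. 1124, Springer, 1985.

\bibitem[CTT]{CTT} I. Coand\u{a}, A. Tikhomirov, G. Trautmann, \emph{Irreducibility and smoothness of the moduli space of mathematical 5-instantons over $\mathbb P_3$}, Internat. J. Math. 14 (2003), 1--45.

\bibitem[E]{E} L. Ein, \emph{Generalized null correlation bundles}, Nagoya Math. J. 111 (1988), 13--24.

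\bibitem[FJ]{FJ} I. Frenkel, M. Jardim, \emph{Complex ADHM equations and sheaves on $\p3$}, J. Algebra 319 (2008), 2913--2937.

\bibitem[HT]{HT} M. Halic, R. Tajarod, \emph{On the rationality of the moduli space of instanton bundles on the projective 3-space}, arXiv:1805.06414.

\bibitem[Har]{Har} J. Harris, \emph{Theta-characteristics on algebraic curves}, Trans. Amer. Math. Soc. 271 (1982), 611--638.

\bibitem[H]{H} R. Hartshorne, \emph{Stable vector bundles of rank 2 on $\p3$}, Math. Ann. 238 (1978), 229--280.

\bibitem[HL]{HL} M. Hauzer, A. Langer, \emph{Moduli spaces of framed perverse instantons on $\p3$}, Glasgow Math. J. 53 (2011), 51--96.

\bibitem[HJM]{HJM} A. A. Henni, M. Jardim, R. V. Martins, \emph{ADHM construction of perverse instanton sheaves}, arXiv:1201.5657.

\bibitem[J]{J} M. Jardim, \emph{Instanton sheaves on complex projective spaces}, Collect. Math. 57 (2006), 69--91.

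\bibitem[JV]{JV} M. Jardim, M. Verbitsky, \emph{Trihyperk\"ahler reduction and instanton bundles on $\C\p3$}, Compositio Math. 150 (2014), 1836--1868; arXiv:1103.4431.

\bibitem[KO]{KO} P. Katsylo, G. Ottaviani, \emph{Regularity of the moduli space of instanton bundles $MI_{\p3}(5)$}, Transform. Groups 8 (2003), 147--158.

\bibitem[L]{L} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry II}, Springer, 2004.

\bibitem[R]{R} A. P. Rao, \emph{Mathematical instantons in characteristic two}, arXiv:alg-geom/9711027.

\bibitem[T1]{T1} A. S. Tikhomirov, \emph{Moduli of mathematical instanton vector bundles with odd $c_2$ on projective space}, Izv. Math. 76 (2012); arXiv:1101.3016.

\bibitem[T2]{T2} A. S. Tikhomirov, \emph{Moduli of mathematical instanton vector bundles with even $c_2$ on projective space}, Izv. Math. 77 (2013).

\end{thebibliography}

\end{document}
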